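\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\reals{{\mathbb R}}
\def\F{{\mathbb F}}
\def\R{{\cal R}}
\def\Y{{\cal Y}}
\def\eps{\varepsilon}
\def\wt{\mathop{\mathrm{wt}}}

\title{A Dichotomy for Range Emptiness and BFS\\ with Semi-Algebraic Ranges in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the planar ranges for which emptiness searching, and thus BFS in the graphs that they induce, can avoid the cost of simplex range searching. Every semi-algebraic family of planar ranges without one-dimensional parts is either \emph{tame} or \emph{wild}, and there is an algorithm that decides which. A tame family admits a dynamic emptiness and reporting structure with near-linear storage and $O(n^\eps)$ query time, for any $\eps>0$. Its graphs can be searched in $O(n^{1+\eps})$ time, and its $K_{t,t}$-free incidence graphs have $O(tn^{1+\eps})$ edges. A wild family realizes every point-line incidence graph. Emptiness and reachability are then at least as hard as Hopcroft's problem, and fast reporting on a pointer machine requires nearly quadratic storage.

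When the thresholds of an edge weight define a tame family, the bottleneck path problem and its bounded-hop version can also be solved in $O(n^{1+\eps})$ time.
\end{abstract}

\section{Introduction}

Let $\R=\{R_q \mid q\in\reals^d\}$ be a \emph{semi-algebraic family} of planar ranges, meaning that the condition $p\in R_q$ is a fixed Boolean combination of polynomial inequalities in $p$ and $q$. An \emph{$\R$-graph} is a directed graph on $n$ vertices, in which each vertex $v$ has a location $p_v\in\reals^2$ and a range $R_{q_v}$, and $(u,v)$ is an edge if and only if $p_v\in R_{q_u}$. For example, disks yield transmission graphs, and circular sectors yield networks of directional antennas.

Such a graph may be dense, so breadth-first search (BFS) is performed on it implicitly. One stores the locations of the undiscovered vertices in a structure that supports deletions and \emph{emptiness queries}, which return a point in a query range if there is one. General-purpose structures of near-linear size answer a query in about $\sqrt n$ time~\cite{AM94}. For some shapes one can do much better. Katz, Saban and Sharir~\cite{KSS} recently performed BFS in near-linear time for sectors whose angles are bounded from below. They found this unexpected, since a sector is cut out by three constraints, and they suggested that time close to $n^{4/3}$ is needed if the angles may be arbitrarily small. Other easy shapes are known, each with an argument of its own.

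In this paper we find the rule behind these examples. The standard source of hardness is \emph{Hopcroft's problem}: given $n$ points and $n$ lines in the plane, decide whether some point lies on some line. We show that it is the only source. A family of ranges is easy to search unless its members can imitate all the lines.

We make one assumption. Call $\R$ \emph{solid} if each range has only finitely many points outside the closure of its interior. All families of open sets are solid, and so are the families of closed disks, sectors, and nondegenerate polygons. As usual, an operation on semi-algebraic sets of constant complexity takes $O(1)$ time. Constants of proportionality may depend on $\R$ and $\eps$.

\subparagraph*{Related work.}
Emptiness searching by shallow partitions is due to Matou\v{s}ek~\cite{Ma92}, and was made dynamic in~\cite{AM95}. Sharir and Shaul~\cite{SS} extended it to semi-algebraic ranges. They obtained $O(n^\eps)$ query time with linear storage for fat triangles and for large circular caps, and left other fat shapes open. BFS in transmission graphs was studied by Kaplan et al.~\cite{KMRS}. On the negative side, Hopcroft's problem can be solved in $O(n^{4/3})$ time~\cite{CZ}, which is optimal for a natural class of algorithms~\cite{Er}. Pointer-machine lower bounds are known for particular ranges, such as slabs and annuli~\cite{AC}.

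The combinatorial counterpart of our question asks for the number of incidences between points and ranges when the incidence graph contains no $K_{t,t}$. Fox et al.~\cite{FPSSZ} gave general polynomial bounds. Chan and Har-Peled~\cite{CHP} gave near-linear bounds for boxes, disks, fat triangles and several other shapes. Basit et al.~\cite{BCSTT} gave near-linear bounds for semilinear relations, and showed that if such a bound fails for an o-minimal relation, then a field can be defined from that relation. This is the closest precursor of our dichotomy. It does not separate easy shapes from hard ones, though, because a field can also be defined from halfplanes.

Bottleneck paths in these graphs have been computed by the shrink-and-bifurcate technique~\cite{BFKKS,CH}. For the antennas of~\cite{KSS} it takes $n^{8/7+o(1)}$ expected time.

\subparagraph*{Our results.}
We prove that every solid semi-algebraic family $\R$ satisfies exactly one of the following.
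\begin{itemize}
\item \emph{$\R$ is tame} (Theorem~\ref{thm:tame}). For every $\eps>0$, emptiness queries on $n$ points can be answered in $O(n^\eps)$ time, with $O(n\log^{O(1)}n)$ preprocessing and polylogarithmic amortized updates. BFS in an $\R$-graph takes $O(n^{1+\eps})$ time. A $K_{t,t}$-free incidence graph of $n$ points and $n$ ranges has $O(tn^{1+\eps})$ edges.
\item \emph{$\R$ is wild} (Theorem~\ref{thm:wild}). Every finite point-line incidence graph is an incidence graph of points and ranges of $\R$, so there are $K_{2,2}$-free instances with $\Omega(n^{4/3})$ incidences. Hopcroft's problem reduces in linear time to offline emptiness, and to reachability in $\R$-graphs. A pointer-machine reporting structure with query overhead $Q$ needs $\Omega(n^2/Q^2)$ storage.
\end{itemize}
The criterion is a first-order sentence over the reals, so it is decidable when the coefficients are rational. The gaps for incidences and for reporting are unconditional. In Section~\ref{sec:bn} we extend the upper bound from BFS to bottleneck paths, with or without a bound on the number of hops.

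One data structure serves all tame families. It alternates levels of orthogonal range trees with levels of shallow partitions, in the spirit of~\cite{KSS}, and tries all semi-algebraic coordinates in turn. The main work is to prove that finitely many levels suffice. If they do not, a compactness argument yields an infinitesimally thin piece of a range that no level can resolve. Either the position and the slope of this piece can be varied independently, and then the family imitates all lines, or the piece approximately follows a slope field. In the latter case we integrate the field and obtain a coordinate that resolves the piece after all.

The theorem does not cover ranges that are curves, such as unit circles, where it would have to address the unit-distance problem. Nor does it cover the undirected antenna graphs and the terrains of~\cite{KSS}, in which an edge depends on more than two parameters of each endpoint. The proof gives no explicit bound on the number of levels.

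\section{The case of wild families}

\subsection{The definition and the lower bounds}

We use standard facts on semi-algebraic sets, such as quantifier elimination, smooth cylindrical decomposition, and semi-algebraic choice; see~\cite{BCR,vdD}.

For each $q$, let $\Pi_q(x,y)$ be the square-free part of the product of those defining polynomials that do not vanish identically at $q$. Regard it as a polynomial in $y$, and let $E_q\subset\mathbb C$ be the finite set of zeros of its leading coefficient and its discriminant. Over an interval that avoids $E_q$, the real roots of $\Pi_q$ form analytic \emph{arcs} $f_{q,1}<f_{q,2}<\cdots$. They cut the vertical slab into open \emph{bands}, each contained in $R_q$ or disjoint from it. The arcs extend holomorphically to any disk that is centered on the real axis and avoids $E_q$.

A \emph{window} is a map of $[0,1]\times[0,2]$ into the plane, of the form
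\[
\Phi(X,Y)=\bigl(x_0+\xi X,\ f(x_0+\xi X)+\rho Y\bigr),
\]
where $\xi,\rho>0$ and $f$ is an arc of some range over $[x_0,x_0+\xi]$. We say that $\R$ is \emph{wild} if for every $\eta>0$ there is a window $\Phi$ with the following property. For every $(A,B)\in[0,1]^2$ there is a range $R\in\R$ such that, throughout the window,
\begin{equation}\label{eq:wild}
\begin{aligned}
Y=AX+B &\ \Longrightarrow\ \Phi(X,Y)\in R,\\
|Y-AX-B|\ge\eta &\ \Longrightarrow\ \Phi(X,Y)\notin R.
\end{aligned}
\end{equation}
Otherwise $\R$ is \emph{tame}. This is a first-order condition, so Tarski's procedure decides it.

\subparagraph*{Examples.}
Sectors of unrestricted angle are clearly wild. In a wild family, $O(n)$ ranges can form a grid with $n^2$ holes. Hence fat convex sets are tame, by the union bound of~\cite{ES}, and so are sectors with angles bounded from below. A large union does not imply wildness, as axis-parallel rectangles show.

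The distinction can be fine. Consider the translates of a cusp over $0<x<1$. At distance $\xi$ from its tip, the slope of the cusp is of order $\xi$, so two translates can drift apart by order $\xi^2$ over a length $\xi$. For the cusp $x^2<y<2x^2$ this is comparable to the thickness, and the translates are tame. For the cusp $x^2<y<x^2+x^3$ it is much larger than the thickness, and the translates are wild.

\subparagraph*{The reductions.}
Let $\R$ be wild. An affine map brings any finite configuration of points and lines to a form in which the points lie in $[0,1]\times[0,2]$ and the lines have coefficients $(A,B)\in[0,1]^2$. Let $\eta$ be smaller than every nonzero value of $|Y-AX-B|$ in the configuration. By~\eqref{eq:wild}, we can replace the points by their images and the lines by ranges, without changing the incidence graph. If the input is given by fractions, the affine map and $\eta$ are found in linear time from the largest numerator and denominator. The window and the ranges can be chosen as semi-algebraic functions of $\eta,A,B$, so each takes $O(1)$ time to compute.

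For reachability, first add two lines $\ell,\ell'$ and two points $o\in\ell$, $o'\in\ell'$, so that $\ell$ contains no input point, and $o'$ lies neither on $\ell$ nor on an input line. The source is located at $o$ and has the range of $\ell$. Each input line becomes a vertex at $o$ with its own range. Each input point becomes a vertex at its own location with the range of $\ell'$. The target is located at $o'$, and it is reachable if and only if the input has an incidence.\footnote{This uses the freedom to pair any location with any range. If the two are tied, as for an antenna at the apex of its sector, the reduction applies to the computation of one BFS layer from the preceding one.}

For reporting we use Chazelle's lemma~\cite{Ch}; see also~\cite[Theorem~2.1]{AC}. Suppose that a pointer-machine structure reports $\kappa$ points in $Q+O(\kappa)$ time. If there are $m$ queries, each containing at least $Q$ points and any two sharing at most one, then the structure has size $\Omega(mQ)$. For $Q\le\sqrt{n/2}$, take the $Q\times\lfloor n/Q\rfloor$ integer grid, and the lines with positive integer coefficients $A\le n/(2Q^2)$ and $B\le n/(2Q)$. These are $\Omega(n^2/Q^3)$ lines with $Q$ points each. The choice $Q\approx n^{1/3}$ also gives $\Omega(n^{4/3})$ incidences with $O(n)$ lines. We have thus proved:

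\begin{theorem}\label{thm:wild}
Let $\R$ be wild.
\begin{enumerate}
\item[(a)] Every finite point-line incidence graph is an incidence graph of points and ranges of $\R$. In particular, $n$ points and $n$ ranges can have $\Omega(n^{4/3})$ incidences without a $K_{2,2}$.
\item[(b)] Hopcroft's problem with rational input reduces in linear time to deciding whether any of $n$ ranges contains any of $n$ points, and to reachability in $\R$-graphs.
\item[(c)] Range reporting in $Q+O(\kappa)$ time on a pointer machine, where $\kappa$ is the output size, requires $\Omega(n^2/Q^2)$ storage.
\end{enumerate}
\end{theorem}

\subsection{A local condition for wildness}

We next show that a family is wild if the position and the slope of a thin band can be varied independently. Fix an index $j$, and write $h_q=f_{q,j}$ and $w_q=f_{q,j+1}-f_{q,j}$. We say that $q$ is \emph{$(C,\Lambda)$-isolated at $(x,\xi)$} if both functions are defined at $x$, the open disk of radius $\xi$ around $x$ avoids $E_q$, and, whenever $|t-x|\le\xi/2$,
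\begin{align*}
0<y-h_q(t)<w_q(x)/C &\ \Longrightarrow\ (t,y)\in R_q,\\
Cw_q(x)\le|y-h_q(t)|\le\Lambda w_q(x) &\ \Longrightarrow\ (t,y)\notin R_q.
\end{align*}
The \emph{jet} of $q$ is the point $z_q=(h_q(x),\xi h_q'(x))$. A \emph{$\Lambda$-square} is an axis-parallel square of side $\Lambda w$, for some $x$ and some $\xi,w>0$, each point of which is the jet of some $q$ that is $(C,\Lambda)$-isolated at $(x,\xi)$ and satisfies $w\le w_q(x)\le4w$.

We need two facts. First, if a square of side $\Omega(1)$ is partitioned into $O(1)$ semi-algebraic sets of constant complexity, then one of them contains a square of side $\Omega(1)$. Indeed, their boundaries meet only $O(g)$ cells of a $g\times g$ grid. It follows that a function of constant complexity with oscillation $O(1)$ is $C^2$, with first and second derivatives $O(1)$, on a subsquare of side $\Omega(1)$. To see this, partition according to whether a partial derivative is above $K$, below $-K$, or in between. The side of the resulting subsquare does not depend on $K$, so the first two cases are impossible for a large constant $K$. Then repeat for the other derivatives.

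Second, by a theorem of Cartwright~\cite{Ca}, a function $F$ that is holomorphic in the unit disk and takes each value at most $N$ times satisfies
\begin{equation}\label{eq:cart}
\max_{|\zeta|\le1/2}|F(\zeta)|=O\Bigl(\max_{0\le i\le N}|F^{(i)}(0)|\Bigr),
\end{equation}
with a constant that depends only on $N$. Hence there is a constant $N\ge1$ for which~\eqref{eq:cart} holds for every linear combination of four arcs, each composed with an affine change of variable and holomorphic in the unit disk. Such a combination is algebraic of bounded degree.

\begin{lemma}\label{lem:square}
If, for some $j$ and $C$, there are $\Lambda$-squares for arbitrarily large $\Lambda$, then $\R$ is wild.
\end{lemma}

\begin{proof}
Fix a $\Lambda$-square. The constants below depend only on $\R$ and $C$. Put $H_q(\zeta)=h_q(x+\xi\zeta)/(\Lambda w)$ and $Z_i=H_q^{(i)}(0)$, for $0\le i\le N$. Choose the isolated $q$ as a semi-algebraic function of its jet. This gives a family $q(u,v)$ over a unit square, with $(Z_0,Z_1)=(u,v)$.

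\emph{Bounding the higher derivatives.} We process $Z_2,\ldots,Z_N$ in turn, passing to subfamilies. We maintain the invariant that the family is parametrized by a square of side $\Omega(1)$, whose coordinates $u,v$ are two of the $Z_i$, and that all processed $Z_i$ have oscillation $O(1)$.

Let $T$ be the next function. Pass to a subsquare of side $2a=\Omega(1)$ on which $T$ is $C^1$, and either both its partial derivatives are at most $1$ in absolute value, or, up to symmetry, $T_v\ge\max\{1,|T_u|\}$. In the first case there is nothing to do. In the second, let $(u_0,v_0)$ be the center and $T_0=T(u_0,v_0)$. For $|u-u_0|\le a/2$, moving first diagonally and then vertically shows that
\[
T(u,v_0+a)\ge T_0+a/2,\qquad T(u,v_0-a)\le T_0-a/2 .
\]
Thus the map $(u,v)\mapsto(u,T)$ covers the square of side $a$ around $(u_0,T_0)$, which we take as the new parameter square.

Finally, pass to a subsquare on which all the $Z_i$ have first and second derivatives $O(1)$. Translate its center to the origin, and write $H_{u,v}$ for $H_{q(u,v)}$.

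\emph{Linearizing.} Put $\tau=\Lambda^{-2/3}$, $F_1=(H_{\tau,0}-H_{0,0})/\tau$, and $F_2=(H_{0,\tau}-H_{0,0})/\tau$. By~\eqref{eq:cart}, for $|\zeta|\le1/2$ we have $F_1,F_2=O(1)$ and
\[
(H_{a\tau,b\tau}-H_{0,0})/\tau=aF_1+bF_2+O(\tau)\qquad\text{for } |a|,|b|\le1 .
\]
Two of the derivatives of $F_1$ at $0$ are equal to $1$ and $0$, and the same two derivatives of $F_2$ are equal to $0$ and $1$. By Montel's theorem, the pairs of holomorphic functions with these properties and this bound form a compact set. Each such pair is linearly independent, so its Wronskian does not vanish identically on $[0,1/8]$. Hence $|F_1F_2'-F_1'F_2|=\Omega(1)$ at some $\zeta_0\in[0,1/8]$.

Consequently there is a constant $\gamma>0$ such that any $\alpha,\beta\in[-\gamma,\gamma]$ are the value and the derivative at $\zeta_0$ of some $aF_1+bF_2$ with $|a|,|b|\le1$. Its second derivative on $[0,1/4]$ is $O(1)$, by Cauchy's estimate.

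\emph{The window.} Put $\delta=\Lambda^{-1/4}$ and $\rho=\gamma\Lambda^{1/12}w$, and let $t=x+\xi(\zeta_0+\delta X)$ for $X\in[0,1]$. Let $q_0=q(0,0)$, and take the window $\Phi(X,Y)=(t,h_{q_0}(t)+\rho Y)$. Given $(A,B)$, choose $\beta=\gamma A$ and $\alpha=\gamma\delta B-\Lambda^{-1/3}/(2C)$. The corresponding $q=q(a\tau,b\tau)$ satisfies
\begin{align*}
h_q(t)-h_{q_0}(t)&=\Lambda w\tau\bigl(\alpha+\beta\delta X+O(\delta^2+\tau)\bigr)\\
&=\rho(AX+B)-\frac{w}{2C}+O(\Lambda^{-1/6}w).
\end{align*}
So the height of $\Phi(X,Y)$ above the arc $h_q$ is
\[
\rho(Y-AX-B)+\frac{w}{2C}+O(\Lambda^{-1/6}w).
\]
Fix $\eta$ and let $\Lambda$ be large. If $Y=AX+B$, this height lies in $(0,w/C)$. If $|Y-AX-B|\ge\eta$, its absolute value lies in $[4Cw,\Lambda w]$. Since $q$ is isolated, \eqref{eq:wild} follows.
\end{proof}

\section{The case of tame families}

\subsection{A multi-level data structure}\label{sec:ds}

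The structure is described by a sequence of \emph{levels}. Level $i$ attaches to each of its canonical subsets a \emph{label} $c_i$, which is a tuple of reals of fixed length. The labels $c_1,\ldots,c_i$ determine a \emph{cell} $U_i\subseteq U_{i-1}$ that contains the subset, where $U_0=\reals^2$. They also determine which queries $q$ \emph{pass} level $i$. There are three kinds of levels.
\begin{itemize}
\item A \emph{comparison level} is given by two real-valued semi-algebraic functions $\phi(p)$ and $\psi(q)$, which may depend on the preceding labels. Its label is an interval $[t_1,t_2]$, and $U_i=\{p\in U_{i-1}\mid t_1\le\phi(p)\le t_2\}$. The query passes if $t_1=t_2$ or $\psi(q)\notin[t_1,t_2]$.
\item A \emph{lower level} uses the sets
\[
D_q=\{(x,y)\mid \text{every } (x,y')\in U_{i-1} \text{ with } y'\le y \text{ lies in } R_q\}.
\]
They are downward closed, and $D_q\cap U_{i-1}\subseteq R_q$. The label encodes a semi-algebraic set $\Delta$, of the constant complexity supplied by Lemma~\ref{lem:part}, and $U_i=U_{i-1}\cap\Delta$. The query passes if $D_q\cap\Delta=\emptyset$.
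\item An \emph{upper level} is symmetric, with $y'\ge y$.
\end{itemize}
A sequence of $\ell$ levels is \emph{complete} if $U_\ell\cap R_q=\emptyset$ for every choice of labels and every $q$ that passes all the levels.

The next lemma is a form of the shallow partition theorem of~\cite{Ma92}, with the generalized test ranges of~\cite{SS}.

\begin{lemma}\label{lem:part}
Let $\{D_q\}$ be a semi-algebraic family of downward closed sets, let $\eps>0$, and let $g$ be a sufficiently large constant. Given a set $S$ of $m\ge g^3$ points, we can compute in $O(m)$ time a partition of $S$ into $O(1)$ parts of size at most $m/g$, each enclosed in a set $\Delta$, and a partition of $\reals^d$ into $O(1)$ regions, so that each region $\sigma$ is of one of two kinds:
\begin{itemize}
\item \emph{heavy:} at least $m/g^3$ points of $S$ lie in every $D_q$ with $q\in\sigma$;
\item \emph{light:} every $D_q$ with $q\in\sigma$ meets at most $g^{2\eps}$ of the sets $\Delta$.
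\end{itemize}
The complexity of the sets $\Delta$ and of the regions does not depend on $g$ or $\eps$.
\end{lemma}

\begin{proof}
Take a $g^{-3}$-net of the sets $\{q\mid p\in D_q\}$, $p\in S$, in linear time~\cite{Ma95}, and stratify its arrangement~\cite{CEGS}. This yields $g^{O(1)}$ regions of constant complexity, each crossed by at most $m/g^3$ of these sets. If a region $\sigma$ is not heavy, the \emph{test set} $D_\sigma=\bigcup_{q\in\sigma}D_q$ contains fewer than $2m/g^3$ points of $S$. It is downward closed and has constant complexity.

Give each test set weight $1$. While the number $m'$ of unassigned points exceeds $m/g$, do the following. Take a $(1/g)$-net of the weighted test sets, of size $O(g\log g)$, for the ranges that consist of the test sets meeting a given $\Delta$. Its members cover at most $m'/2$ points. Their vertical sections at each abscissa are nested. By the Davenport--Schinzel bound~\cite{SA}, the complement of their union therefore splits into at most $g^{1+\eps}$ sets $\Delta$, each of which is a vertical slab or line minus one test set. One of these contains $\lceil m'/(2g^{1+\eps})\rceil$ unassigned points, and we make that many points a part. The test sets that meet this $\Delta$ carry at most a $1/g$ fraction of the weight, and we double their weights.

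There are $O(g^{1+\eps}\log g)$ rounds, each multiplying the total weight by at most $1+1/g$. Hence each test set is doubled $O(g^\eps\log g)$ times, which is at most $g^{2\eps}-1$. The remaining points form a last part, with $\Delta=\reals^2$.
\end{proof}

\subparagraph*{The structure.}
Suppose that we have a complete sequence of $\ell$ levels. A node of level $i$ stores labels $c_1,\ldots,c_{i-1}$ and a set $S\subseteq U_{i-1}$ of $m$ points. It is a leaf if $m<g^3$. Otherwise we split $S$ into labeled parts. At a comparison level, the parts consist of the points at which $\phi$ is below, equal to, and above its median, and each is labeled by the interval that its values span. At a lower or upper level we use Lemma~\ref{lem:part}, and store with each heavy region the list of its common points.

Each part gets a child of level $i+1$, provided that $i<\ell$, whose labels include the label of the part. It also gets a child of level $i$ with the old labels, unless it is the median part of a comparison. Every point is stored in $O(\log^\ell n)$ nodes, so the construction takes $O(n\log^\ell n)$ time.

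A query $q$ scans the leaves that it reaches. If it falls in a heavy region of a node, then any point on the list of that region is in $R_q$. For reporting, we scan all of $S$ and charge the cost to the output. In every other case, $q$ proceeds in each part to the child of level $i+1$ if it passes, and to the child of level $i$ if it does not. A part that is passed at level $\ell$ is discarded, which is correct by completeness.

The query fails to pass at most one part at a comparison node, and at most $g^{2\eps}$ parts at any other node. Hence it visits $O(n^{2\ell\eps})$ nodes. Since $\ell$ does not depend on $\eps$, we may rescale $\eps$ and write this bound as $O(n^\eps)$.

To delete a point, we remove it from all its lists. A node built on $m$ points is rebuilt, with its descendants, when it has lost $m/(2g^3)$ of them. This keeps the lists of heavy regions at least half full, at polylogarithmic amortized cost. Insertions are handled by the logarithmic method~\cite{BS}.

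\subparagraph*{Incidences.}
Consider $n$ points and $n$ ranges with no $K_{t,t}$. Query with each range, and treat nodes with $m<tg^3$ as leaves. The leaves account for $O(tn^\eps)$ incidences per range. A heavy region of a larger node is reached by fewer than $t$ ranges, since these ranges share $t$ points. So that node accounts for $O(tm)$ incidences. The total is $O(tn^{1+\eps})$.

\subsection{Finitely many levels suffice}

It remains to find a complete sequence. We start with two lemmas. The first, in the spirit of Yomdin's quantitative Sard theorems~\cite{YC}, says that in a tame family the jets of isolated bands lie near a curve. Let $M_0$ be the real closure of the field generated by the coefficients that define $\R$. It is countable.

\begin{lemma}\label{lem:curve}
Let $\R$ be tame. For every $j$ and every integer $C\ge1$ there are an integer $\Lambda$ and a semi-algebraic family, defined over $M_0$, of sets $\Gamma_{x,\xi}\subset\reals^2$ of dimension at most one, with the following property. If $q$ is $(C,\Lambda)$-isolated at $(x,\xi)$, then $z_q$ is within $L_\infty$-distance $3\Lambda w_q(x)$ of $\Gamma_{x,\xi}$.
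\end{lemma}

\begin{proof}
By Lemma~\ref{lem:square}, we can choose $\Lambda$ so that there is no $\Lambda$-square. For given $(x,\xi)$, let $\Omega$ be the set of pairs $(z_q,w_q(x))$, over all isolated $q$. On the set of jets, put $\omega(z)=\inf\{w\mid(z,w)\in\Omega\}$. Take a cylindrical decomposition adapted to $\Omega$, uniformly in $(x,\xi)$. Refine it so that on each open cell of jets, $\omega$ is $C^1$, and $\omega$ and the four functions $\partial_i\omega\pm1/(2\Lambda)$ have constant signs. Let $\Gamma_{x,\xi}$ be the union of the lower-dimensional cells in the plane of jets.

Suppose that the claim fails for $q$. Then the closed square of radius $3\Lambda w_q(x)$ around $z_q$ lies in one open cell. If $\omega\equiv0$ there, then $\Omega$ contains all pairs $(z,w)$ with $0<w<\omega^+(z)$, for some positive continuous function $\omega^+$. So we get a $\Lambda$-square by taking $w$ small enough.

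Otherwise put $w_0=\omega(z_q)$, so that $0<w_0\le w_q(x)$. Both partial derivatives of $\omega$ are at most $1/(2\Lambda)$ in absolute value, or else $\omega$ would become negative within the square. On the square of side $\Lambda w_0/2$ centered at $z_q$ we thus have $|\omega-w_0|\le w_0/4$. This is a $\Lambda$-square with $w=w_0/2$, again a contradiction.
\end{proof}

The second lemma expresses the fact that the logarithm is not semi-algebraic.

\begin{lemma}\label{lem:log}
Consider a semi-algebraic family of $C^1$ functions $e$, each defined on some interval $[t_1,t_2]$ that does not contain $0$, and satisfying $e'(t)\le1/|t|$. Then $e(t_2)-e(t_1)$ is bounded from above by a constant.
\end{lemma}

\begin{proof}
Let $V(\lambda)$ be the supremum of $0$ and of the differences $e(t_2)-e(t_1)$, over the members with $1/\lambda\le t_2/t_1\le\lambda$. The function $V$ is semi-algebraic and nondecreasing, and $V(\lambda)\le\ln\lambda$. If it were unbounded, it would grow at least as fast as a positive power of $\lambda$.
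\end{proof}

\subparagraph*{A brief review of real closed fields.}
We work in an ultrapower $\F$ of $\reals$, to which all first-order statements over $\reals$ transfer, including the two lemmas. For a real closed subfield $M$ and a tuple $a$, let $M\langle a\rangle$ be the real closure of $M(a)$ in $\F$. Its elements are exactly the values at $a$ of the \emph{$M$-definable} functions, that is, those that are semi-algebraic over $M$. An $M$-definable subset of $\F$ is a finite union of points and intervals with endpoints in $M\cup\{\pm\infty\}$. For single elements we have the \emph{exchange property}: if $b\in M\langle a\rangle\setminus M$ then $a\in M\langle b\rangle$. We write $u\lesssim v$ if $|u|\le N|v|$ for some ordinary integer $N$, and $u\asymp v$ if both $u\lesssim v$ and $v\lesssim u$.

\begin{proposition}\label{prop:complete}
Every solid tame family has a complete sequence of levels.
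\end{proposition}

\begin{proof}
Form an infinite sequence of levels, in which the three kinds alternate. Let the comparison levels run through all pairs $(\phi,\psi)$ of $M_0$-definable functions, in finitely many labels each. There are countably many pairs, and we use each one at some point after its labels have been introduced.

Suppose that no prefix is complete. For each $\ell$, choose labels, a query that passes the first $\ell$ levels, and a point of $U_\ell$ in its range. Taking the ultraproduct of these choices, we obtain over $\F$ labels $c_1,c_2,\ldots$, a query $q$ that passes all levels, and a point $p=(x,y)$ of $R_q$ that lies in $U=\bigcap_iU_i$. Put
\[
M=M_0\langle c_1,c_2,\ldots\rangle,\qquad L=M\langle x\rangle .
\]
The comparison levels guarantee the following.
\begin{enumerate}
\item[($*$)] For every $M$-definable $\phi:\F^2\to\F$ and every $\psi\in M\langle q\rangle$, there are $i$ and $t_1\le t_2$ in $M$, such that $\phi(U_i)\subseteq[t_1,t_2]$, and either $t_1=t_2$ or $\psi\notin[t_1,t_2]$.
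\end{enumerate}
Taking an indicator function for $\phi$, and $\psi=1/2$, we see that an $M$-definable set that meets $U$ contains $U_i$ for all large $i$.

\medskip\noindent\emph{Step 1: The ordinate.}
Let $p'=(x,y')\in U\cap R_q$, and let $Z$ be an $M$-definable set containing $p'$. Consider a lower level $i$ with $U_{i-1}\subseteq Z$. Since $p'\in\Delta$ and $q$ passes, $p'\notin D_q$. Hence $Z\setminus R_q$ has a point vertically below $p'$. By symmetry, it also has one vertically above $p'$.

In particular $y\notin L$, for otherwise $Z$ could be the graph of a function. Let $\Y$ be the set of all $y'\in\F$ such that no element of $L$ lies between $y$ and $y'$, inclusive. It is convex, and $\{x\}\times\Y\subseteq U$, because the section of each $U_i$ at $x$ is $L$-definable. We claim:
\begin{enumerate}
\item[(A)] Every maximal interval of the section of $R_q$ at $x$ that meets $\Y$ has both endpoints in $\Y$.
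\item[(B)] For every $a\in M\langle q\rangle$, the field $L\langle a\rangle$ is disjoint from $\Y$.
\end{enumerate}
For (A), let the interval contain $y'\in\Y$, and suppose that its lower endpoint $f$ is not in $\Y$. Then $f\le\mu<y'$ for some $\mu\in L\cup\{-\infty\}$. A set $Z$ whose section at $x$ is $(\mu,\infty)$ contradicts the preceding observation. The upper endpoint is symmetric.

For (B), let $y'\in L\langle a\rangle\cap\Y$. As $y'\notin L$, exchange gives $a=\phi(x,y')$ for some $M$-definable $\phi$. Apply ($*$) with $\psi=a$. Since $(x,y')\in U$, we get $a=t_1=t_2\in M$, so $y'\in L$, a contradiction.

The rest of the proof constructs a violation of (B).

\medskip\noindent\emph{Step 2: The abscissa.}
If $x\in M$, the endpoints in (A) belong to $M\langle q\rangle$, contrary to (B). So $x\notin M$. We claim:
\begin{enumerate}
\item[(C)] Every $M\langle q\rangle$-definable subset of $\F$ that contains $x$ contains an interval $[x_1,x_2]$, with $x_1<x<x_2$ and $x_1,x_2\in M$. In particular, $x\notin M\langle q\rangle$.
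\item[(D)] For every nonzero $u\in M\langle q,x\rangle$ there is $c_0\in M$ with the following property. Whenever $c\in M$ and $|x-c|\le|x-c_0|$, we have $u\asymp b|x-c|^\lambda$ for some positive $b\in M\langle q\rangle$ and some $\lambda\in\mathbb Q$.
\end{enumerate}
For (C), apply ($*$) to the first coordinate and to each boundary point of the set, and intersect the resulting intervals.

Claim (D) is a simple case of the preparation theorem (see~\cite{vdDS}). The element $u$ satisfies an equation $\sum_iP_i(x)u^i=0$, with polynomials $P_i$ over $M\langle q\rangle$. The two largest terms are comparable, so $u\asymp|P_i(x)/P_{i'}(x)|^{1/(i'-i)}$ for some $i\ne i'$. Factor these polynomials into linear factors $x-\alpha$ and quadratic factors $(x-\alpha)^2+\beta^2\asymp\max\{|x-\alpha|,|\beta|\}^2$. By (C) there is $c_0\in M$ with $|x-c_0|\le|x-\alpha|$ for all these $\alpha$. For $c$ as in (D) we then have $|x-\alpha|\asymp\max\{|x-c|,|c-\alpha|\}$. So each factor is comparable either to an element of $M\langle q\rangle$ or to a power of $|x-c|$.

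\medskip\noindent\emph{Step 3: A thin band.}
As $x\notin M\langle q\rangle$, it avoids $E_q$ and the abscissae of the finitely many exceptional points in the definition of solidity. Hence $p$ lies in the closure of a band contained in $R_q$, and by (A) this band meets $\Y$ at $x$. Among all such bands take one whose section at $x$ is longest. Let it lie between $h=f_{q,j}$ and $f_{q,j+1}$, and put $w=w_q(x)$. By (A), $[h(x),h(x)+w]\subseteq\Y$. We claim:
\begin{enumerate}
\item[(E)] Every $y'$ with $y'-h(x)\lesssim w$ belongs to $\Y$.
\end{enumerate}
Otherwise there is $\mu\in L$ with $\mu-h(x)\lesssim w$. Say that $\mu<h(x)$, the case $\mu>h(x)+w$ being symmetric, and put $u=h(x)-\mu$. The interval $[u,u+w]$ avoids $L$, and contains $[u,(1+1/N)u]$ for some integer $N$. So no element of $L$ is comparable to $u$, as a rational multiple of it would lie in this interval. By (D), $u\asymp b|x-c|^\lambda$. No element of $L$ lies between these two numbers, so $\mu+b|x-c|^\lambda\in\Y$. This contradicts (B), with $a=b$.

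\medskip\noindent\emph{Step 4: The band is isolated.}
Choose an integer $C_0$ such that every arc whose vertical distance from $h$ at $x$ is $\lesssim w$ is at distance less than $C_0w$. If $C_0w\le|y'-h(x)|\lesssim w$, then $y'\in\Y$ by (E), and $(x,y')$ lies in a band whose section is longer than $w$. By our choice of band, $(x,y')\notin R_q$.

Apply (D) to $w$, obtaining $c_0$, and then $b_0,\lambda_0$ for $c=c_0$. For some integer $N_1$, the inequalities
\begin{equation}\label{eq:width}
1/N_1\le\frac{w_q(t)}{b_0|t-c_0|^{\lambda_0}}\le N_1
\end{equation}
hold at $t=x$. Take an integer $C_1\ge2^{|\lambda_0|}N_1^2$, put $C=C_0C_1$, and let $\Lambda$ be given by Lemma~\ref{lem:curve}. By (C) there is an interval around $x$, with endpoints in $M$, in which every $t$ has the following properties:
\begin{itemize}
\item it differs from $c_0$ and from the real parts of the points of $E_q$;
\item it satisfies~\eqref{eq:width};
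\item $(t,y')\notin R_q$ whenever $C_0w_q(t)\le|y'-h(t)|\le C_1\Lambda w_q(t)$.
\end{itemize}
Let $c$ be the endpoint nearer to $x$, and put $\xi=|x-c|\in L$. Then $\xi\le|x-c_0|$, so~\eqref{eq:width} gives $w/C_1\le w_q(t)\le C_1w$ for $|t-x|\le\xi/2$. Hence $q$ is $(C,\Lambda)$-isolated at $(x,\xi)$.

Lemma~\ref{lem:curve} now yields a point $(\tilde y,\tilde z)\in\Gamma_{x,\xi}$ with
\[
\tilde y-h(x)\lesssim w,\qquad \tilde z-\xi h'(x)\lesssim w .
\]
The set $\Gamma_{x,\xi}$ is $L$-definable and has dimension at most one, and $\tilde y\notin L$ by (E). Therefore $\tilde z\in L\langle\tilde y\rangle$. In other words, the slope of the band is approximately a function of its position.

\medskip\noindent\emph{Step 5: Integrating the slope field.}
By (D), $w\asymp b\xi^\lambda$ with $b\in M\langle q\rangle$. We rescale so that the band has roughly constant thickness. For any $q'$ put $\hat h_{q'}(t)=f_{q',j}(t)/|t-c|^\lambda$, and put $v_0=\tilde y/\xi^\lambda$. The number $\tilde z/\xi^{\lambda+1}-\lambda v_0/(x-c)$ lies in $M\langle x,v_0\rangle$, so it equals $\sigma(x,v_0)$ for some $M$-definable function $\sigma$. Since $\hat h_q'(x)=h'(x)/\xi^\lambda-\lambda\hat h_q(x)/(x-c)$, we have, after multiplying $b$ by an integer,
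\[
|\hat h_q(x)-v_0|\le b,\qquad|\hat h_q'(x)-\sigma(x,v_0)|\le b/\xi .
\]
The elements $x,v_0$ are algebraically independent over $M$. So $(x,v_0)$ lies in an $M$-definable open cylindrical cell $W$, on which $\sigma(t,v)$ is $C^1$ and $\partial\sigma/\partial v$ has constant sign.

Given an interval $[x_1,x_2]$ that avoids $c$, call a pair $(q',b')$ with $b'>0$ \emph{admissible} if $\hat h_{q'}$ is $C^1$ on the interval, and for every $t$ in it there is $v$ such that
\[
(t,v)\in W,\qquad|\hat h_{q'}(t)-v|\le b',\qquad|\hat h_{q'}'(t)-\sigma(t,v)|\le b'/|t-c| .
\]
By (C) we can choose $x_1<x<x_2$ in $M$ so that $(q,b)$ is admissible. The set of admissible pairs is $M$-definable. Assume that $\partial\sigma/\partial v\le0$. The other case is symmetric, by reversing the direction of $t$ and using $x_2$ in place of $x_1$.

Let $(q_1,b_1)$ and $(q_2,b_2)$ be admissible, and suppose that $e=\hat h_{q_1}-\hat h_{q_2}$ vanishes at $x_1$. At any $t$ where $e(t)>b_1+b_2$, the corresponding values of $v$ satisfy $v_1>v_2$. Thus $\sigma(t,v_1)\le\sigma(t,v_2)$, and
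\[
e'(t)\le(b_1+b_2)/|t-c| .
\]
If $e(x)>b_1+b_2$, apply Lemma~\ref{lem:log} to $e/(b_1+b_2)$, as a function of $t-c$, from the last point before $x$ at which $e=b_1+b_2$. These functions belong to one semi-algebraic family, with $q_1,q_2,b_1,b_2,c$ and the endpoints as parameters. The same argument applies to $-e$. We obtain an ordinary integer $N_2$, independent of the two pairs, such that
\begin{equation}\label{eq:close}
|\hat h_{q_1}(x)-\hat h_{q_2}(x)|\le N_2(b_1+b_2).
\end{equation}
Now let $a=\hat h_q(x_1)\in M\langle q\rangle$, and put
\[
G=\sup\bigl\{\hat h_{q'}(x)-N_2b'\ \bigm|\ (q',b')\text{ is admissible and }\hat h_{q'}(x_1)=a\bigr\}.
\]
This set is $L\langle a\rangle$-definable. It contains $\hat h_q(x)-N_2b$, and by~\eqref{eq:close} it is bounded from above by $\hat h_q(x)+N_2b$. Hence $G\in L\langle a\rangle$, and $\xi^\lambda G-h(x)\lesssim w$. By (E), the element $\xi^\lambda G$ of $L\langle a\rangle$ lies in $\Y$. This contradicts (B).
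\end{proof}

We combine the proposition with the structure of Section~\ref{sec:ds}. To perform BFS, we query once with the range of each discovered vertex, and delete the reported vertices. This gives:

\begin{theorem}\label{thm:tame}
Let $\R$ be solid and tame, and let $\eps>0$.
\begin{enumerate}
\item[(a)] A set of $n$ points can be preprocessed deterministically, in $O(n\log^{O(1)}n)$ time and storage, so that an emptiness query takes $O(n^\eps)$ time, and reporting $\kappa$ points takes $O(n^\eps+\kappa)$ time. Updates take polylogarithmic amortized time.
\item[(b)] BFS in an $\R$-graph can be performed in $O(n^{1+\eps})$ time.
\item[(c)] If the incidence graph of $n$ points and $n$ ranges of $\R$ contains no $K_{t,t}$, then it has $O(tn^{1+\eps})$ edges.
\end{enumerate}
\end{theorem}

Comparing part (c) with Theorem~\ref{thm:wild}(a), we see that the classification of a solid family depends neither on the coordinates nor on the defining formula.

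\subsection{The corresponding bottleneck path problem}\label{sec:bn}

Let $\wt(q,p)\in[0,\infty]$ be a semi-algebraic weight, and let $G_r$ consist of the edges $(u,v)$ with $\wt(q_u,p_v)\le r$. Given $s$, $t$ and $k$, we seek the smallest $r^*$ for which $G_{r^*}$ has an $s$-$t$ path with at most $k$ edges. The choice $k=n$ gives the unrestricted problem. We assume that the sets $\{p\mid\wt(q,p)\le r\}$, indexed by $(q,r)$, form a solid tame family. For directional antennas, the weight is the distance from the apex inside the wedge and $\infty$ outside it, so these sets are sectors.

In this subsection $O^*(\cdot)$ hides factors of the form $n^{O(\eps)}$. By applying parametric search~\cite{Me} to the emptiness query, we can find in $O^*(1)$ time a stored point that minimizes $\wt(q,\cdot)$.

\subparagraph*{A monotone BFS.}
A \emph{step} takes the discovered, unfinished vertex $u$ with the lexicographically smallest pair (layer, index), and finds its lightest edge to an undiscovered vertex. If the weight is at most $r$, the step discovers that vertex, and otherwise it finishes $u$. The \emph{key} of the step is the triple (layer of $u$, index of $u$, $0$ or $1$), where $0$ stands for a discovery. We encode the triples, in lexicographic order, by integers of size $O(n^2)$. Let $\beta\approx n^\eps$ be a power of two. We pad the run with idle steps of maximal key, so that its length $T\ge 2n$ is a power of $\beta$.

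The steps are performed in the order of their keys. When $r$ grows, the layer of a vertex cannot increase, and if it stays the same, then so does the layer of its old parent. Hence neither the key of discovering a given vertex nor the key of finishing it can increase. It follows that the key of the $i$-th step is nonincreasing in $r$, and so is the sum $\Sigma_i(r)$ of the first $i$ keys. Two runs therefore coincide through step $i$ if and only if they have the same value of $\Sigma_i$.

We will undo and repeat steps, by logging the changes to memory, so we cannot rely on amortization. Instead we use a standard batching schedule. Put $J=\log_2T+1$. At the end of each aligned dyadic block of steps, rebuild every node that has lost at least $m/(2g^3J)$ points during that block, where $m$ is its size when it was last built. Any prefix of the run is a union of at most $J$ completed blocks, so no node loses more than $m/(2g^3)$ points. A block of $\lambda$ steps, including the rebuilding for the blocks within it, now takes $O^*(\lambda)$ time, whatever preceded it.

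\subparagraph*{The search.}
We use a recursive procedure. It receives an aligned block of $\lambda$ steps, where $\lambda$ is a power of $\beta$, and an interval $I=[r_1,r_2)$ on which all runs coincide before the block. It also receives an oracle for an unknown $\bar r\in I$, which decides whether a given value is at most $\bar r$. It returns a subinterval, of the same form and containing $\bar r$, on which all runs coincide through the block. A single step needs one oracle call. A longer block is split into $\beta$ sub-blocks, which are handled in order.

For a sub-block that ends at step $i$, run it at $r_1$ and just below $r_2$. If the two values of $\Sigma_i$ agree, execute the sub-block, perform the rebuilding that falls due within the current block, and move on. Otherwise let $\theta$ be their average, and let $r'$ be the smallest value in $I$ with $\Sigma_i(r')\le\theta$. We have an oracle for $r'$, since $r\le r'$ if and only if $\Sigma_i>\theta$ just below $r$. It costs $O^*(\lambda/\beta)$ time, including the undoing and redoing of steps. A recursive call on the sub-block, with this oracle, returns an interval whose left endpoint is $r'$. We undo that call, ask our own oracle about $r'$, and replace $I$ by $[r_1,r')$ or by $[r',r_2)$.

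Each such round halves the range of the integer $\Sigma_i$ on $I$, so a sub-block needs $O(\log n)$ rounds. The procedure thus calls its own oracle $O(\beta\log n)$ times. Its remaining cost satisfies
\[
W(\lambda)=O(\beta\log n)\bigl(W(\lambda/\beta)+O^*(\lambda)\bigr),\qquad W(1)=O^*(1).
\]
The recursion has depth $O(1/\eps)$, so $W(T)=O^*(n)$. After checking that $r^*$ is finite, we start with the whole run, with $I=[0,\infty)$, and with $\bar r=r^*$, for which BFS is an oracle. The left endpoint of the returned interval is $r^*$. Rescaling $\eps$, we obtain:

\begin{theorem}
Suppose that the sublevel sets of a semi-algebraic weight form a solid tame family. Then the bottleneck path problem and its bounded-hop version can be solved deterministically in $O(n^{1+\eps})$ time, for any $\eps>0$.
\end{theorem}

\end{document}
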